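\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pat}[1]{H\langle #1\rangle}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\spn}{span}

\title{Implicit representations of hereditary families\\ of graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
An implicit representation of a family of graphs gives each vertex of each member a short label, so that two labels determine whether their vertices are adjacent. The implicit graph conjecture asserted that $O(\log N)$ bits suffice for every hereditary family with $2^{O(N\log N)}$ members on $N$ vertices. Hatami and Hatami disproved it with families that need $N^{1/2-\varepsilon}$ bits. Alon proved an upper bound of the form $N^{1-c}$, where $c>0$ depends on the family, and the correct exponent was left open.

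We show that $O(\sqrt N\log N)$ bits always suffice, and that this is best possible up to the constant factor. More generally, for $r$-uniform hypergraphs the answer is $\Theta(N^{1-1/r}\log N)$, and we obtain tight bounds for faster growing families too. For graphs defined by the zero-patterns of boundedly many polynomials of bounded degree in bounded dimension, over any field, we prove that the exponent is strictly smaller than $1/2$.
\end{abstract}

\section{Introduction}

If each vertex of an $N$-vertex rooted tree records its own name and the name of its parent, then the adjacency of two vertices can be read off from two strings of $O(\log N)$ bits. In 1988, Kannan, Naor and Rudich \cite{KNR} and Muller \cite{Mu} began to study which families of graphs can be described locally in this manner. Logarithmic labels are now known for many families, for example for planar graphs, where $(1+o(1))\log_2N$ bits are enough \cite{DEGJMM}.

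Let $\cF$ be a family of $r$-uniform hypergraphs that is closed under isomorphism, and let $\cF_N$ be the set of its members with vertex set $[N]$. The function $N\mapsto|\cF_N|$ is the \emph{speed} of $\cF$. The family is \emph{hereditary} if it contains all induced subhypergraphs of its members, and we call it \emph{factorial} if its speed is at most $2^{O(N\log N)}$. A \emph{decoder of size $\ell$} is a function $\Phi:(\{0,1\}^{\ell})^r\to\{0,1\}$. It \emph{represents} a hypergraph $H$ if there is a labeling $L:V(H)\to\{0,1\}^\ell$ such that for all distinct vertices $v_1,\dots,v_r$,
$$\{v_1,\dots,v_r\}\in E(H)\quad\Longleftrightarrow\quad\Phi(L(v_1),\dots,L(v_r))=1.$$
Let $\ell_\cF(N)$ be the smallest size of a decoder that represents every member of $\cF_N$. Up to an additive $O(\log N)$, this is the binary logarithm of the number of vertices in a smallest hypergraph containing all members of $\cF_N$ as induced subhypergraphs. As in \cite{A,HH}, no restriction is placed on the running time of the decoder.

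\subsection{Factorial families of graphs}

The labels determine the graph, so $|\cF_N|\le 2^{N\ell_\cF(N)}$. Hence only factorial families can have logarithmic labels. The implicit graph conjecture, posed as a question in \cite{KNR} and as a conjecture by Spinrad \cite{Sp}, stated that the converse holds for hereditary families. It stood for over thirty years, until Hatami and Hatami \cite{HH} constructed, for every $\varepsilon>0$, a hereditary factorial family that requires labels of size $N^{1/2-\varepsilon}$.

This left the problem of how long the labels of a hereditary factorial family may need to be, and in particular whether $1/2$ is the right exponent \cite{HH,A}. Alon \cite{A} used spanning paths of low crossing number to prove that $\ell_\cF(N)=O(N^{1-1/d}\log N)$, where $d$ depends on $\cF$ and may be arbitrarily large. Polylogarithmic bounds are known under additional assumptions, namely if $\cF$ is closed under all subgraphs \cite{BDSZZ}, or has speed at most $N!\,2^{O(N)}$ \cite{BDSZ}. To our knowledge, no upper bound with an absolute exponent smaller than $1$ was known in general. Our first theorem solves the problem.

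\begin{theorem}\label{thm:main}
Every hereditary factorial family of graphs $\cF$ satisfies
$$\ell_\cF(N)=O(\sqrt N\log N).$$
Moreover, there is a hereditary factorial family of graphs with $\ell_\cF(N)=\Omega(\sqrt N\log N)$.
\end{theorem}

\noindent
Equivalently, every such family has induced-universal graphs with $N^{O(\sqrt N)}$ vertices, and this cannot be improved.

\subsection{Hypergraphs and larger speeds}

For hereditary families of graphs of speed $2^{\Omega(N^2)}$, Bonamy, Esperet, Groenland and Scott \cite{BEGS} proved that the counting bound $\frac1N\log_2|\cF_N|$ is asymptotically the truth. The next theorem covers the speeds in between, and all uniformities. It says that $\ell_\cF(N)$ is controlled by the members of $\cF$ with only $N^{1-1/r}$ vertices.

\begin{theorem}\label{thm:upper}
For every $r\ge2$ there exist $C=C(r)$ and $N_0=N_0(r)$ with the following property. Let $g:[1,\infty)\to\mathbb{R}$ be nondecreasing with $g(x)\ge x\log_2x$. Let $\cF$ be a hereditary family of $r$-uniform hypergraphs such that $|\cF_h|\le2^{g(h)}$ for all $h\geq 1$. Then for $N\ge N_0$,
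$$\ell_\cF(N)\le C\,g(N^{1-1/r}).$$
\end{theorem}

\noindent
We complement it with the following lower bound.

\begin{theorem}\label{thm:lower}
Let $r\ge2$, and let $g(x)=x\log_2x$, or $g(x)=x^\beta$ with $1<\beta<r$. There is a hereditary family $\cF$ of $r$-uniform hypergraphs such that $|\cF_h|\le2^{O(g(h))}$ and $\ell_\cF(N)=\Omega(g(N^{1-1/r}))$.
\end{theorem}

Thus the worst-case label size is $\Theta(N^{1-1/r}\log N)$ for factorial families, and $\Theta(N^{\beta(1-1/r)})$ for families of speed $2^{O(N^\beta)}$. Theorem \ref{thm:main} is the case $r=2$ of the first statement.

\subsection{Algebraic and semi-algebraic graphs}

Many natural factorial families are defined by polynomials. Following Sudakov and Tomon \cite{ST}, call an $r$-uniform hypergraph \emph{algebraic of complexity $(n,d,m)$} over a field $\F$ if its vertices are points of $\F^n$, and whether an $r$-tuple is an edge is a Boolean function of which of $m$ polynomials of degree at most $d$ vanish on it. The answer must not depend on the order of the tuple. If $\F=\mathbb{R}$ and the function may use the signs of the polynomials, the hypergraph is \emph{semi-algebraic}. The polynomials and the Boolean function may vary from one hypergraph to another.

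For semi-algebraic graphs, sublinear labels are discussed in \cite{A}, and Cardinal and Sharir \cite{CS} obtained labels of size $O(N^{1-2/(n+1)+\varepsilon})$ by polynomial partitioning. This exponent tends to $1$ with the dimension. Theorem \ref{thm:upper} gives an exponent that does not depend on the complexity, and is smaller for all $n\ge4$.

\begin{corollary}\label{cor:semi}
The $r$-uniform semi-algebraic hypergraphs of complexity $(n,d,m)$ have labels of size $O_{r,n,d,m}(N^{1-1/r}\log N)$. The same is true for algebraic hypergraphs over any given field.
\end{corollary}

\noindent
For algebraic graphs we go below the square root, so they are never extremal in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:algebraic}
Let $\cF$ be the family of algebraic graphs of complexity $(n,d,m)$ over a field $\F$. Then
$$\ell_\cF(N)=O_{n,d,m}\big(N^{1/2-\delta}(\log N)^{O(1)}\big),\qquad\text{where }\ \delta=\frac1{16\left(\binom{n+d}d+1\right)}.$$
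\end{theorem}

Our starting point is the method by which Sudakov and Tomon \cite{ST} found large cliques or independent sets in algebraic graphs. It combines two facts. First, the matrix of a polynomial has bounded rank, so it has no large nonsingular triangular submatrix. A process in which each step finds something not explained by the earlier steps must therefore stop soon. Second, polynomials have few zero-patterns. In our setting, the first fact shows that a random sample of about $\sqrt N$ vertices explains almost all adjacencies, and the second shows that the relevant information about the sample fits into every label. A general hereditary family has no rank. However, the logarithm of the number of patterns consistent with what has been seen can take over both roles, and this leads to Theorem \ref{thm:upper}.

\medskip

Section \ref{sect:tools} collects our tools and derives Corollary \ref{cor:semi} from Theorem \ref{thm:upper}. Theorems \ref{thm:upper}, \ref{thm:lower} and \ref{thm:algebraic} are proved in Sections \ref{sect:upper}, \ref{sect:lower} and \ref{sect:algebraic}, respectively. We close with some open questions.

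\section{Properties of hereditary families}\label{sect:tools}

\subsection{Notation and preliminaries}

We write $\log$ for the binary logarithm and $V^{(j)}$ for the set of $j$-element subsets of $V$. We use the standard estimate that a binomial random variable $X$ satisfies
\begin{equation}\label{eq:chernoff}
\mathbb{P}(X\ge t)\le2^{-t}\qquad\text{if }t\ge6\,\mathbb{E}X.
\end{equation}

The next lemma will let a vertex store many bits of information at a cost that depends only on how unexpected they are. Describing an outcome by its index in a shared random list is a familiar device in communication complexity, see e.g.\ \cite{HJMR}.

\begin{lemma}\label{lemma:hitting}
Let $b$ be a positive integer and $\lambda\geq 0$. Given at most $2^b$ boxes of volume at least $2^{-\lambda}$ in a cube $[0,1)^{w}$, there is a list of $\lceil b2^\lambda\rceil$ points that meets each of them.
\end{lemma}

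\begin{proof}
A list of this many independent uniform points misses a given box with probability at most $e^{-b}$, and $2^be^{-b}<1$.
\end{proof}

\subsection{Patterns}

In this subsection and the next, $\cF$ and $g$ are as in Theorem \ref{thm:upper}. Let $H\in\cF$, and let $X=(x_1,\dots,x_h)$ be a sequence of vertices of $H$, with repetitions allowed. The \emph{pattern} $\pat X$ is the $0$-$1$ vector indexed by $[h]^{(r)}$ whose entry at $e$ is $1$ exactly when $\{x_t:t\in e\}$ is an edge of $H$. Let $\Pi_h$ be the set of all patterns of sequences of length $h$, over all $H\in\cF$.

\begin{lemma}\label{lemma:patterns}
We have $\log|\Pi_h|\le2g(h)$.
\end{lemma}

\begin{proof}
The pattern is determined by the partition of $[h]$ according to equal entries, together with the hypergraph induced on the distinct entries, numbered by first appearance. There are at most $h^h\le2^{g(h)}$ partitions. Since $\cF$ is hereditary and $g$ is nondecreasing, each partition allows at most $2^{g(h)}$ hypergraphs.
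\end{proof}

\subsection{Predicting edges}

Order $[h]^{(r)}$ lexicographically. For a $0$-$1$ vector $a$ indexed by $[h]^{(r)}$ and a coordinate $e$, consider the members of $\Pi_h$ that agree with $a$ on all coordinates before $e$. Let $p_e(a)$ be the proportion of them that also agree with $a$ at $e$. If there are no such members, put $p_e(a)=1/2$. For $J\subset[h]$, define
$$q_J(a)=\prod_{e\in[h]^{(r)}:\,J\subset e}p_e(a)\qquad\text{and}\qquad c_J(a)=-\log q_J(a)\geq 0.$$
These functions depend only on $\cF$ and $h$, so a decoder may use them. We think of $q_J$ as a prediction of the coordinates containing $J$ from the other coordinates, and of $c_J$ as its cost.

The following lemma is our substitute for the rank bound: in any pattern, few coordinates can be unexpected. It is a pointwise form of the chain rule behind Han's inequality \cite{Han}.

\begin{lemma}\label{lemma:predict}
\begin{enumerate}
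\item[(i)] Fix $J$, and fix the entries of $a$ at all coordinates that do not contain $J$. Then the sum of $q_J(a)$ over all choices of the remaining entries is $1$.
\item[(ii)] If $a\in\Pi_h$ and $j\le r$, then $\sum_{J\in[h]^{(j)}}c_J(a)\le2^{r+1}g(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $p_e(a)$ depends only on the entries of $a$ up to and including $e$, and its values for the two choices of the entry at $e$ add up to $1$. So (i) follows by summing over the free entries one at a time, from the last to the first.

For $a\in\Pi_h$, the product of all $p_e(a)$ telescopes to $1/|\Pi_h|$. Each $e$ contains $\binom rj$ sets of size $j$, so the sum in (ii) equals $\binom rj\log|\Pi_h|$. Now apply Lemma \ref{lemma:patterns}.
\end{proof}

Let $Q$ and $T$ be sequences of vertices, and let $J\subset[\,|Q|+|T|\,]$ have size $|T|$. Write $Q*_JT$ for the sequence that has $T$ in the positions $J$ and $Q$ in the other positions, both in their original order. We next find a sample from which most tuples are cheap to predict. The averaging is in the spirit of the leave-one-out argument of Haussler, Littlestone and Warmuth \cite{HLW}.

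\begin{lemma}\label{lemma:sample}
Let $H\in\cF$, let $P$ be a sequence of $p\geq 0$ vertices, let $U\subset V(H)$ be nonempty, and let $k$ be a positive integer. There exist $S\in U^k$ and sets $J_j\in[p+k+j]^{(j)}$ for $j=2,\dots,r$, such that the concatenation $Q=(P,S)$ satisfies
$$\sum_{j=2}^r\sum_{T\in U^j}c_{J_j}\big(\pat{Q*_{J_j}T}\big)\le2^{r+1}r!\,g(p+k+r)\sum_{j=2}^r\left(\frac{|U|}k\right)^j.$$
\end{lemma}

\begin{proof}
Fix $j$, and let $X\in U^{k+j}$ be uniformly random. The last $k+j$ positions of $(P,X)$ contain $\binom{k+j}j\ge k^j/r!$ sets of size $j$. By Lemma \ref{lemma:predict}(ii), one of them, which we call $J_j$, satisfies
$$\mathbb{E}\,c_{J_j}\big(\pat{P,X}\big)\le\frac{2^{r+1}r!\,g(p+k+r)}{k^j}.$$
If $S\in U^k$ and $T\in U^j$ are independent and uniform, then $(P,S)*_{J_j}T$ has the same distribution as $(P,X)$. Hence the required inequality holds in expectation over $S$, and so it holds for some $S$.
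\end{proof}

\subsection{Zero-patterns}

The \emph{zero-pattern} of a list of polynomials at a point records which of them vanish there. Over the reals, the \emph{sign-pattern} records their signs in $\{-,0,+\}$. Part (i) below is due to R\'onyai, Babai and Ganapathy \cite{RBG}. Part (ii) is a version of Warren's theorem \cite{W}, see \cite[Theorem 6.2.1]{Ma}.

\begin{lemma}\label{lemma:zero}
Consider $M$ polynomials of degree at most $d$ in $w$ variables over a field $\F$.
\begin{enumerate}
\item[(i)] They have at most $\binom{Md+w}w\le(Md+1)^w$ zero-patterns.
\item[(ii)] If $\F=\mathbb{R}$ and $M\ge w\ge2$, they have at most $(50dM/w)^w$ sign-patterns.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Corollary \ref{cor:semi}]
Regard the coordinates of the $N$ vertices and the coefficients of the defining polynomials as $nN+O(1)$ variables. The hypergraph is determined by the Boolean function, for which there are $O(1)$ choices, and by the zero-pattern or sign-pattern of $m\binom Nr$ fixed polynomials of degree at most $d+1$ in these variables. By Lemma \ref{lemma:zero}, both families are factorial. They are also hereditary, so Theorem \ref{thm:upper} applies with $g(x)$ a large multiple of $x\log x$.
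\end{proof}

\section{An upper bound for hereditary families}\label{sect:upper}

Here we prove Theorem \ref{thm:upper}. Each vertex stores the pattern that it forms with a sample, and a short string that corrects the predictions for the tuples containing it. Lemma \ref{lemma:sample} bounds the length of this string only on average. The vertices for which it is too long are passed to a further round with a longer sample.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $N$ be large in terms of $r$, and put
$$\kappa=N^{1-1/r},\qquad k_i=\left\lceil\frac\kappa{2^{i+2}}\right\rceil,\qquad\lambda=4\cdot2^{r+1}r!\cdot r4^r\cdot g(\kappa).$$

\medskip\noindent\textbf{The levels.}
For each $H\in\cF_N$, we define sets $[N]=V_0\supset V_1\supset\dots$ with $|V_i|\le N/4^i$, and sequences $Q_0,Q_1,\dots$ with $|Q_i|=k_0+\dots+k_i$, each an initial segment of the next. Let $Q_{-1}$ be the empty sequence.

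Suppose that $V_i$ and $Q_{i-1}$ are defined. If $V_i$ is empty, we stop. Otherwise, apply Lemma \ref{lemma:sample} with $P=Q_{i-1}$, $U=V_i$ and $k=k_i$, to get $Q_i$ and sets $J_{i,2},\dots,J_{i,r}$. For $T\in V_i^j$ with $2\le j\le r$, let
$$a_{i,T}=\pat{Q_i*_{J_{i,j}}T},$$
and call $c_{J_{i,j}}(a_{i,T})$ the \emph{cost} of $T$ in round $i$. The \emph{load} of $u\in V_i$ in this round is the total cost of all such $T$ with first entry $u$.

Since $V_i$ is nonempty, $i\le\log N$. Therefore
$$|Q_i|+r\le\kappa/2+\log N+1+r\le\kappa.$$
For $2\le j\le r$ we have $N^{j-1}\le\kappa^j$ and $j\le2(j-1)$, so
$$\frac{|V_i|^{j-1}}{k_i^j}\le4^j\cdot\frac{N^{j-1}}{\kappa^j}\cdot\frac{2^{ij}}{4^{i(j-1)}}\le4^r.$$
By Lemma \ref{lemma:sample}, the sum of the loads is at most $\lambda|V_i|/4$. Let $V_{i+1}$ be the set of vertices of $V_i$ with load greater than $\lambda$. Then $|V_{i+1}|\le|V_i|/4$, as required.

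The \emph{level} of a vertex $u$ is the unique $i$ with $u\in V_i\setminus V_{i+1}$. The load of $u$ in this round is at most $\lambda$. We fix all these choices, for every $H\in\cF_N$.

\medskip\noindent\textbf{The corrections.}
Suppose we are given $h$, a set $J\subset[h]$, and the entries of a vector at all coordinates $e\in[h]^{(r)}$ that do not contain $J$. By Lemma \ref{lemma:predict}(i), we can divide $[0,1)$ into consecutive half-open intervals, one for each completion $a$ of the vector, taken in lexicographic order, so that the interval $I_J(a)$ of $a$ has length $q_J(a)$. Thus $a$ can be recovered from $J$, the given entries, and any point of $I_J(a)$.

Let $\mathcal{T}=\bigcup_{j=2}^r[N]^j$. For $H\in\cF_N$ and a vertex $u$ of level $i$, consider the box of all $\xi\in[0,1)^{\mathcal{T}}$ such that
\begin{equation}\label{eq:box}
\xi(T)\in I_{J_{i,j}}(a_{i,T})\quad\text{for all $2\le j\le r$ and all $T\in V_i^j$ with first entry $u$.}
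\end{equation}
Its volume is at least $2^{-\lambda}$, because the load of $u$ is at most $\lambda$. There are at most $N2^{N^r}\le2^{2N^r}$ pairs $(H,u)$. By Lemma \ref{lemma:hitting}, there is a single list $\xi_1,\xi_2,\dots$ of $\lceil2N^r2^\lambda\rceil$ points that meets all these boxes. This list is part of the decoder.

\medskip\noindent\textbf{The labels.}
The label of a vertex $u$ of level $i$ consists of
\begin{itemize}
\item the numbers $u$ and $i$, and the sets $J_{i,2},\dots,J_{i,r}$;
\item the pattern $\pat{Q_i,u}$, given by its index in $\Pi_{|Q_i|+1}$;
\item an index $s(u)$ such that $\xi_{s(u)}$ satisfies \eqref{eq:box}.
\end{itemize}
By Lemma \ref{lemma:patterns}, this takes $2g(\kappa)+\lambda+O_r(\log N)=O_r(g(\kappa))$ bits.

\begin{claim}\label{claim:decode}
Let $T$ be a sequence of $j$ distinct vertices, $1\le j\le r$, and let $i$ be the smallest level of an entry of $T$. Then $\pat{Q_i,T}$ can be computed from the labels of the entries of $T$, by a rule that does not depend on $H$.
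\end{claim}

\begin{proof}
We use induction on $j$. For $j=1$, the pattern is part of the label. Let $j\ge2$. Reordering $T$ only permutes the coordinates of the pattern in a known way, so we may assume that the first entry $u$ has level $i$. Note that $T\in V_i^j$, and that $J=J_{i,j}$ appears in the label of $u$.

Let $T'$ be obtained from $T$ by deleting one entry, and let $i'\ge i$ be the smallest level in $T'$. By induction we know $\pat{Q_{i'},T'}$. As $Q_i$ is an initial segment of $Q_{i'}$ of known length, we also know $\pat{Q_i,T'}$. Letting $T'$ vary, we obtain the entries of $a_{i,T}$ at all coordinates that do not contain $J$.

The labels contain the names of the entries of $T$ and the index $s(u)$, so we can look up $\xi_{s(u)}(T)$. By \eqref{eq:box}, this is a point of $I_J(a_{i,T})$. Hence we recover $a_{i,T}$, which is $\pat{Q_i,T}$ up to a known permutation of the coordinates.
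\end{proof}

For $j=r$, the entry of $\pat{Q_i,T}$ at the last $r$ positions tells us whether the vertices of $T$ form an edge. So we have a decoder of size $O_r(g(\kappa))$ that represents all of $\cF_N$.
\end{proof}

\section{A matching lower bound}\label{sect:lower}

We now prove Theorem \ref{thm:lower}. As Hatami and Hatami \cite{HH} did, we take the hereditary closure of a collection of random hypergraphs that is just large enough to defeat every decoder. The difference is that all our hypergraphs on $N$ vertices lie inside one fixed host. Once the position of an induced subhypergraph is known, each of its potential edges then costs only one bit. This removes the loss of $N^\varepsilon$.

Let $g$ be as in Theorem \ref{thm:lower}, and put $\kappa=N^{1-1/r}$ and $p=g(\kappa)/\kappa^r$. Fix $0<\varepsilon<1/2$ such that $p\le N^{-r\varepsilon}$ for all large $N$. Constants in this section may depend on $r$ and $g$.

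\begin{lemma}\label{lemma:host}
There is $c>0$ such that for every large $N$, some $r$-uniform hypergraph $\Gamma_N$ on $[N]$ has the following properties.
\begin{enumerate}
\item[(i)] It has at least $cNg(\kappa)$ edges.
\item[(ii)] Every set of $h\le N^\varepsilon$ vertices spans at most $2h/\varepsilon$ edges.
\item[(iii)] Every set of $h$ vertices, $N^\varepsilon<h\le\kappa$, spans $O(g(h))$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Include each $r$-set independently with probability $p$. The expected number of edges is $p\binom Nr=(1+o(1))Ng(\kappa)/r!$, so (i) holds with probability $1-o(1)$ for $c=1/(2\cdot r!)$.

Let $1\leq h\le N^\varepsilon$ and $t=\lceil2h/\varepsilon\rceil\ge4h$. A given set of $h$ vertices spans at least $t$ edges with probability at most
$$\left(\frac{eh^rp}t\right)^t\le(h^{r-1}p)^t\le N^{-\varepsilon t}\le N^{-2h}.$$

Now let $N^\varepsilon<h\le\kappa$. The function $g(x)/x^r$ is decreasing for $x\ge3$, so $h^rp\le g(h)$. By \eqref{eq:chernoff}, a given set of $h$ vertices spans at least $6g(h)+2h\log N$ edges with probability at most $N^{-2h}$. Here $h\log N\le\varepsilon^{-1}h\log h=O(g(h))$.

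By the union bound, (ii) or (iii) fails with probability at most $\sum_{h\ge1}N^hN^{-2h}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $N$ be large and $\ell=\lfloor cg(\kappa)/2\rfloor$. A decoder of size $\ell$ represents at most $2^{N\ell}$ hypergraphs on $[N]$. By Lemma \ref{lemma:host}(i), these include at most half of the spanning subhypergraphs of $\Gamma_N$. Choose $M=2^{r\ell}+1$ spanning subhypergraphs of $\Gamma_N$ independently and uniformly. There are $2^{2^{r\ell}}$ decoders of size $\ell$, so the probability that one of them represents all $M$ is at most $2^{2^{r\ell}-M}<1$. Hence there is a set $\mathcal{H}_N$ of $2^{O(g(\kappa))}$ spanning subhypergraphs of $\Gamma_N$ that no single decoder of size $\ell$ represents. Since labels can be padded, no smaller decoder does either.

Let $\cF$ consist of all hypergraphs isomorphic to an induced subhypergraph of a member of some $\mathcal{H}_N$. Then $\cF$ is hereditary and $\ell_\cF(N)=\Omega(g(N^{1-1/r}))$.

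It remains to bound $|\cF_h|$ for $h\ge2$. Each member of $\cF_h$ comes from a number $N$, a hypergraph in $\mathcal{H}_N$, and an injection $[h]\to[N]$. If $h\le N^\varepsilon$, it has at most $2h/\varepsilon$ edges. The total number of hypergraphs on $[h]$ with so few edges is $2^{O(h\log h)}$.

Otherwise $N<h^{1/\varepsilon}$, and there are $2^{O(h\log h)}$ choices for $N$ and the injection. Fix them. If $h\le\kappa$, then Lemma \ref{lemma:host}(iii) leaves $2^{O(g(h))}$ possibilities. If $h>\kappa$, there are at most $|\mathcal{H}_N|\le2^{O(g(h))}$ possibilities. Altogether, $|\cF_h|\le2^{O(g(h))}$.
\end{proof}

\section{Shorter labels for algebraic graphs}\label{sect:algebraic}

This section contains the proof of Theorem \ref{thm:algebraic}. Let $D=\binom{n+d}d$. Expanding in the monomials of its first argument, we can write a polynomial of degree at most $d$ on $\F^n\times\F^n$ as $f(u,v)=x_u\cdot y_v$ with $x_u,y_v\in\F^D$. This is the rank bound used in \cite{ST}.

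Thus we consider two disjoint index sets $A$ and $B$ of size $N$, and vectors $x_u$ $(u\in A)$ and $y_v$ $(v\in B)$ in $\F^D$. Call $(u,v)$ \emph{orthogonal} if $x_u\cdot y_v=0$. Orthogonal complements refer to the standard bilinear form, so $(W^\perp)^\perp=W$ for every subspace $W$. We say that a set of pairs \emph{has labels of size $\ell$} if membership of $(u,v)$ can be decided from $\ell$-bit labels of $u$ and $v$, by a decoder that does not depend on the vectors. Every label includes the name of its vertex. Constants may depend on $D$, and $\tO(\cdot)$ also hides a fixed power of $\log N$.

Given a list $\Sigma$ of vectors, call a subspace \emph{$\Sigma$-definable} if it is a sum of subspaces of the forms $\spn(I)$ and $I^\perp$, with $I\subset\Sigma$.

\begin{lemma}\label{lemma:definable}
Let $\Sigma$ be a list of at most $k$ vectors, $2\le k\le N$, and let $W_v$ be a $\Sigma$-definable subspace for each $v\in B$. Then $\{(u,v):x_u\in W_v\}$ has labels of size $O(k\log N)$.
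\end{lemma}

\begin{proof}
There is a set $\Psi$ of $O(1)$ polynomial maps $(\F^D)^D\to\F^D$ of degree at most $D$ with the following property. For any $z_1,\dots,z_D$, both their span and its orthogonal complement are spanned by some of the vectors $\psi(z_1,\dots,z_D)$, $\psi\in\Psi$. Indeed, take the $D$ projections, and all the vectors of signed minors that Cramer's rule produces for the kernel, over all choices of pivot rows and columns.

Let $\Sigma_0$ be $\Sigma$, padded with zero vectors to length $k+1$. Let $\Sigma_{i+1}$ be the list of all $\psi(z_1,\dots,z_D)$ with $\psi\in\Psi$ and $z_1,\dots,z_D$ entries of $\Sigma_i$. If a subspace is spanned by entries of $\Sigma_i$, then both it and its orthogonal complement are spanned by entries of $\Sigma_{i+1}$. So $W_v$ is spanned by entries of $\Sigma_1$, and $W_v^\perp$ by entries of $\Sigma_2$. For $u\in A$, let
$$Z_u=\{z\in\Sigma_2:x_u\cdot z=0\}^\perp.$$
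This subspace contains $x_u$, and it is spanned by entries of $\Sigma_3$.

We have $x_u\in W_v$ if and only if $Z_u$ is orthogonal to $W_v^\perp$. Indeed, if $x_u\in W_v$, then the entries of $\Sigma_2$ that span $W_v^\perp$ are orthogonal to $x_u$, and hence to $Z_u$. Conversely, if $Z_u$ is orthogonal to $W_v^\perp$, then $x_u\in Z_u\subset W_v$.

Let $u$ store the positions of at most $D$ entries of $\Sigma_3$ that span $Z_u$, and let $v$ store the positions of at most $D$ entries of $\Sigma_2$ that span $W_v^\perp$. Both also store the zero-pattern of all products $z'\cdot z$ with $z'\in\Sigma_3$ and $z\in\Sigma_2$. These products are $k^{O(1)}$ fixed polynomials of degree $O(1)$ in the $D(k+1)$ coordinates of $\Sigma_0$. By Lemma \ref{lemma:zero}(i), the zero-pattern can be specified with $O(k\log k)$ bits.
\end{proof}

\begin{lemma}\label{lemma:onestep}
Let $A'\subset A$ and $2\le k\le N$. There is a set of orthogonal pairs in $A'\times B$ that has labels of size $O(k\log N)$ and, for every $v\in B$, omits only $O(|A'|\log N/k)$ of the orthogonal pairs in $A'\times\{v\}$. In particular, if $|A'|\le k^2$, then the set of all orthogonal pairs in $A'\times B$ has labels of size $\tO(k)$.
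\end{lemma}

\begin{proof}
We may assume $A'\neq\emptyset$. For $v\in B$ and a subspace $W$ spanned by some of the vectors $x_u$, let
$$X(v,W)=\{u\in A':x_u\cdot y_v=0,\ x_u\notin W\}.$$
There are at most $N(N+1)^D$ such sets. Sampling at random and taking a union bound, we find at most $k$ elements of $A'$ that meet each of these sets of size more than $(2D+2)|A'|\log N/k$. Let $\Sigma$ be the list of their vectors, and let $W_v$ be the span of the entries of $\Sigma$ orthogonal to $y_v$. The sample misses $X(v,W_v)$, so this set has size $O(|A'|\log N/k)$. Now apply Lemma \ref{lemma:definable}. For the last statement, let $v$ also list the elements of $X(v,W_v)$.
\end{proof}

This already gives labels of size $\tO(\sqrt N)$. To do better, we use a smaller sample, which spans the neighborhoods of only a few lucky vertices. Then either a vertex has a lucky neighbor to learn from, or its unexplained neighbors lie in a few small clusters.

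\begin{proof}[Proof of Theorem \ref{thm:algebraic}]
Let $N$ be large, $\delta=1/(16(D+1))$ and $K=\lceil N^{1/2-\delta}\rceil$. It is enough to show that the set of orthogonal pairs has labels of size $\tO(K)$. A vertex of an algebraic graph can then store its two labels for each of the $m$ polynomials, together with the Boolean function. Zero vectors can be marked by one extra bit and replaced arbitrarily, so assume that all vectors are nonzero. We write the set of orthogonal pairs as a union of five sets, each having labels of size $\tO(K)$.

Apply Lemma \ref{lemma:onestep} with $A'=A$ and $k=K$, and again with the roles of $A$ and $B$ exchanged. This gives the first two sets. The remaining orthogonal pairs form a bipartite graph $R$ with maximum degree at most $\Delta=(2D+2)N\log N/K$. Write $R(u)$ for the neighborhood of a vertex $u$ in this graph.

The next step follows the cleaning argument in the regularity lemma of \cite{ST}. For $u\in A$, start with $R(u)$. As long as we can lower the dimension of the span of the corresponding vectors $y_v$ by deleting at most $2K$ elements, we do so. This happens at most $D$ times. The vertex $u$ lists the at most $2DK$ deleted elements, which gives the third set. Let $R'(u)$ be what remains, and let $Y_u=\spn\{y_v:v\in R'(u)\}$. Then
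\begin{equation}\label{eq:robust}
|\{v\in R'(u):y_v\notin Y\}|>2K\quad\text{for every proper subspace $Y$ of $Y_u$.}
\end{equation}

Put
$$\theta=\left(\frac{K^2}{2N}\right)^D\qquad\text{and}\qquad M=\left\lceil\frac{2\ln N}\theta\right\rceil=\tO(N^{2\delta D}).$$
Call $u,u'\in A$ \emph{close} if $|R(u)\cap R(u')|>K/M$, and call a subset of $A$ \emph{scattered} if no two distinct elements of it are close. By \eqref{eq:robust}, if $R'(u)$ is nonempty, then $u$ is close to itself.

\begin{claim}\label{claim:lucky}
There exist a list $\Sigma$ of $O(K)$ vectors and $\Sigma$-definable subspaces $W_v\subset y_v^\perp$ such that for every $v\in B$, the set
$$U_v=\{u\in A:v\in R'(u),\ x_u\notin W_v\}$$
has no scattered subset of size $M$.
\end{claim}

\begin{proof}
Start with the empty list and $W_v=\{0\}$ for all $v$. Call $v$ \emph{active} if the current set $U_v$ has a scattered subset of size $M$. We show that by adding at most $2DK$ vectors to $\Sigma$, we can increase $\dim W_v$ for all active $v$ at once. The sets $U_v$ only shrink and $\dim y_v^\perp<D$, so after $D$ such rounds no vertex is active.

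Let $S_1,\dots,S_D$ be independent random subsets of $B$, each containing every element independently with probability $K/N$. Let $S$ be their union. Fix an active $v$ and a scattered set $\{u_1,\dots,u_M\}\subset U_v$. The sets
$$B_i=R'(u_i)\setminus\bigcup_{j\ne i}R(u_j)$$
are pairwise disjoint, and $|R'(u_i)\setminus B_i|\le K$. By \eqref{eq:robust}, for every proper subspace of $Y_{u_i}$, more than $K$ elements of $B_i$ have their vectors outside it.

Reveal $S_1,\dots,S_D$ in turn. While the vectors of the chosen elements of $B_i$ do not span $Y_{u_i}$, the next set enlarges their span with probability at least
$$1-(1-K/N)^K\ge\frac{K^2}{2N},$$
where we used $K^2\le N$. So the vectors of $B_i\cap S$ span $Y_{u_i}$ with probability at least $\theta$. These $M$ events are independent, as the sets $B_i$ are disjoint. Hence all of them fail with probability at most $e^{-\theta M}\le N^{-2}$. Also, $|S|\le2DK$ with probability at least $1/2$. We can therefore fix $S$ with $|S|\le2DK$ such that one of the events occurs for every active $v$. Add the vectors $y_w$, $w\in S$, to $\Sigma$.

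Let $v$ be active, and let $i$ be an index for which its event occurs. Then $Y_{u_i}^\perp$ is $\Sigma$-definable. It lies in $y_v^\perp$, because $v\in R'(u_i)$. It contains $x_{u_i}$, because all edges of $R$ are orthogonal pairs. As $x_{u_i}\notin W_v$, replacing $W_v$ with $W_v+Y_{u_i}^\perp$ increases its dimension.
\end{proof}

The fourth set is $\{(u,v):x_u\in W_v\}$. It consists of orthogonal pairs, and it has labels of size $\tO(K)$ by Lemma \ref{lemma:definable}. Every orthogonal pair $(u,v)$ that is not yet covered satisfies $u\in U_v$.

Choose $B^*\subset B$ by including each element independently with probability $\sigma=3M\ln N/K=o(1)$. Two given close vertices, possibly equal, have no common $R$-neighbor in $B^*$ with probability at most $N^{-3}$. Let
$$t=6\sigma\Delta=\tO(N^{2\delta D+2\delta}).$$
By \eqref{eq:chernoff}, a given $u\in A$ has more than $t$ neighbors in $B^*$ with probability at most $2^{-t}\le N^{-2}$. Fix $B^*$ for which none of these events occurs.

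For $v\in B$, take a maximal scattered subset of $U_v$, and let $C_v$ be the set of its $R$-neighbors in $B^*$. By Claim \ref{claim:lucky}, $|C_v|\le Mt$. Each $u\in U_v$ is close to a member of the scattered subset, and so $u\in R(w)$ for some $w\in C_v$.

For every $w\in B^*$, Lemma \ref{lemma:onestep} with $k=\lceil\sqrt\Delta\rceil$ gives labels of size $\tO(\sqrt\Delta)$ for the orthogonal pairs in $R(w)\times B$. Call these the \emph{$w$-labels}. Let $u\in A$ store $w$ and its own $w$-label for every $w\in R(u)\cap B^*$. Let $v\in B$ do the same for every $w\in C_v$. The fifth set consists of the orthogonal pairs $(u,v)$ for which $u$ and $v$ store a common $w$. It contains all pairs with $u\in U_v$, and it has labels of size
$$\tO\big(Mt\sqrt\Delta\big)=\tO\big(N^{4\delta D+2\delta+1/4+\delta/2}\big)=\tO\big(N^{1/2-3\delta/2}\big),$$
since $\delta(4D+4)=1/4$. This is $\tO(K)$, which completes the proof.
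\end{proof}

\section{Concluding remarks}

The families in Theorem \ref{thm:lower} are built from random choices, and it would be interesting to find a natural factorial family that needs labels of polynomial size. For algebraic and semi-algebraic graphs of bounded complexity, we know of no lower bound beyond $\Omega(\log N)$, so the original conjecture may still hold for them. A first question is whether Theorem \ref{thm:algebraic} extends to semi-algebraic graphs. Our proof uses that chains of subspaces are short, and chains of convex cones need not be. Another question is whether $\delta$ in Theorem \ref{thm:algebraic} can be replaced by an absolute constant.

The decoder in Theorem \ref{thm:upper} counts the patterns that extend a given partial pattern, and it consults a very long random list. We do not know whether labels of size $N^{1/2+o(1)}$ for semi-algebraic graphs can be decoded in time polynomial in their length.

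\end{document}
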